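\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{introreal}{Theorem \ref{realization}}
\newtheorem*{introword}{Theorem \ref{word}}
\newtheorem*{intromain}{Theorem \ref{main}}
\newtheorem*{introiso}{Corollary \ref{iso}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fox}[2]{\frac{\partial #1}{\partial #2}}

\begin{document}

\title[Universality of Higher-Order Alexander Modules]{Higher-Order Alexander Modules of 3-Manifolds Are Universal and Their Degrees Are Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
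\maketitle

\section{Introduction}

\subsection{Summary of Results}

Let $X$ be a compact orientable 3-manifold with fundamental group $G$, and let $\Gamma_n=G/G_r^{(n+1)}$ be the quotients of $G$ by its rational derived series. Building on \cite{COT,Co}, S. Harvey \cite{Ha} studied the first homology of the $\Gamma_n$-cover of $X$. Its torsion submodule is the $n$th-order Alexander module $\A_n(X)$. From this homology she extracted a rank $r_n(X)$ and degrees $\delta_n(\psi)$ and $\overline\delta_n(\psi)$ for $\psi\in H^1(X;\Z)$. These integers give lower bounds for the Thurston norm, and they obstruct fibrations of $X$ and symplectic structures on $X\times S^1$.

For $n=0$ the theory is commutative algebra. For $n\geq1$ it raises two basic questions. Which modules occur? Can the ranks and degrees be computed? We show that every finitely presented module over a free solvable group occurs as a submodule, and that the ranks and degrees are computable exactly when $n\leq1$.

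One might have expected the opposite. The word problem is solvable in 3-manifold groups \cite{AFW}, the homology of their covers is constrained by Poincar\'e duality, and the higher-order modules of a knot have no $\Z$-torsion \cite{St}. Our first theorem says that for links and closed manifolds no such tameness is inherited by the modules. Throughout, a \emph{link exterior} is the exterior of a link in $S^3$.

\begin{introreal}
Let $n\geq0$, let $F$ be a finitely generated free group, and let $V$ be a finitely presented right $\Z[F/F^{(n+1)}]$-module. There are a free group $\Phi$ with $F$ as a free factor, and a 3-manifold $X$, such that
\begin{enumerate}
\item $\Gamma_n(X)=G/G^{(n+1)}\cong\Phi/\Phi^{(n+1)}$, and
\item $V$ embeds $F$-equivariantly in $\A_n(X)$.
\end{enumerate}
We may take $X$ to be a link exterior, or to be closed and hyperbolic.
\end{introreal}

By (1), the modules of $X$ of order less than $n$ are those of a trivial link. We apply the theorem to a module that simulates a Turing machine.

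\begin{introword}
For each $n\geq2$ there are a link exterior and a closed hyperbolic 3-manifold for which both $G/G^{(n+1)}$ and $G/G_r^{(n+1)}$ have unsolvable word problem.
\end{introword}

In \cite[Section 6]{Ha} the degrees are obtained by diagonalizing a Fox matrix over a skew polynomial ring. To carry this out one must recognize when two elements of $\Gamma_n$ are equal. P. Horn \cite{Ho} gave an algorithm for the first-order invariants of knots. Theorem \ref{word} shows that the Fox calculus procedure breaks down at order two, and our main result shows that no other procedure can replace it.

\begin{intromain}
For $n\leq1$ the invariants $r_n$, $\delta_n$ and $\overline\delta_n$ of compact orientable 3-manifolds are computable. For each $n\geq2$, each of them is Turing equivalent to the halting problem, already for link exteriors and already for closed hyperbolic 3-manifolds. In each of these two classes it is undecidable whether $r_n=0$, and $\delta_n=\overline\delta_n$ remains uncomputable among the manifolds with $r_n=0$.
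\end{intromain}

The Thurston norm itself is computable \cite{TW}. So is the $L^2$-analogue of the degrees, which equals the norm for aspherical manifolds with empty or toroidal boundary other than the solid torus \cite{FL}. Thus the solvable lower bounds are strictly harder to compute than the quantity they bound. It is also impossible to compare the higher-order invariants of two manifolds.

\begin{introiso}
For each $n\geq2$ there is no algorithm that decides whether two link exteriors, or two closed hyperbolic 3-manifolds, have isomorphic groups $\Gamma_{n+1}$. Nor is there one that decides whether their modules $H_1(X;\Z\Gamma_n)$ are equivalent.
\end{introiso}

For arbitrary finitely presented groups, unsolvable word problems in solvable quotients go back to V. Remeslennikov \cite{Re} and O. Kharlampovich \cite{Kh}. Finitely presented modules with unsolvable word problem over metabelian groups appear in the work of U. Umirbaev \cite{Um} and of M. Lohrey and B. Steinberg \cite{LS}. Lemma \ref{machine} is a variant of those constructions, included for completeness. The handle attachments in Lemma \ref{degree} follow Harvey's realization theorem \cite[Section 11]{Ha}.

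The new step is to place an arbitrary module inside a 3-manifold. Imposing a relation by surgery creates a dual generator, which then disturbs the relation. We therefore work with the dual generators themselves, on which each \emph{generator} of a presentation imposes a relation. These relations come multiplied by unwanted factors. We arrange for the factors to lie in the group ring of an abelian normal subgroup, and then force them to act invertibly.

The results stop short of a classification, since Theorem \ref{realization} prescribes a submodule rather than the whole module. Our examples have $r_0>0$, so they say nothing about knots. We also do not determine whether the limit of $\overline\delta_n$ as $n\to\infty$ is computable.

\subsection{Outline of Paper}

Section \ref{sec:inv} recalls the invariants and collects three tools. We prove the Realization Theorem in Section \ref{sec:real} and apply it to the word problem in Section \ref{sec:word}. Section \ref{sec:surgery} describes two surgeries that turn the triviality of a word into a value of $r_n$ or $\delta_n$. The applications to computability are in Section \ref{sec:app}.

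\section{The Higher-Order Invariants}\label{sec:inv}

We follow \cite[Sections 3--5]{Ha}. Put $G_r^{(0)}=G$, and let $G_r^{(k+1)}$ be the kernel of $G_r^{(k)}\to H_1(G_r^{(k)};\Q)$. The ordinary derived series is written $G^{(k)}$. The two series agree as long as the successive quotients of the ordinary one are torsion-free. In particular they agree for free groups.

The ring $\Z\Gamma_n$ is an Ore domain, with skew field of fractions $\mathcal K_n$. The module $H_1(X;\Z\Gamma_n)$ is the abelianization of $G_r^{(n+1)}$, with $\Gamma_n$ acting on the right by conjugation. Its rank is $r_n(X)$ and its torsion submodule is $\A_n(X)$. Two such modules are \emph{equivalent} if they are isomorphic over some isomorphism of the coefficient rings.

Let $\psi\colon G\to\Z$ be onto, and let $\K_n$ be the skew field of fractions of the group ring of $\ker(\psi\colon\Gamma_n\to\Z)$. Then $\Z\Gamma_n$ localizes to a skew Laurent polynomial ring $\K_n[t^{\pm1}]$. The degree $\delta_n(\psi)$ is the $\K_n$-dimension of the torsion submodule of $H_1(X;\K_n[t^{\pm1}])$. One sets $\overline\delta_n(\psi)=\delta_n(\psi)$ if $r_n(X)=0$, and $\overline\delta_n(\psi)=0$ otherwise. All of these depend only on $G$ and $\psi$.

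We use the usual Fox derivatives, with $\partial(uv)=\partial u+u\,\partial v$, and write $[u,v]=uvu^{-1}v^{-1}$. Suppose the derivatives are evaluated in $\Z\Gamma$ for a quotient $\Gamma$. Then $\partial$ is additive on products of words that are trivial in $\Gamma$, and
\begin{align}
\partial(hwh^{-1})&=h\,\partial w &&\text{if $w=1$ in $\Gamma$,}\label{conj}\\
\partial[u,v]&=(1-v)\,\partial u+(u-1)\,\partial v &&\text{if $u$ and $v$ commute in $\Gamma$.}\label{comm}
\end{align}
Cohomology with $\Z\Gamma$ coefficients is a right module. With the above convention for homology, Poincar\'e duality is an isomorphism of right modules.

\begin{lemma}\label{step}
Suppose that a homomorphism $G\to E$ induces an isomorphism from $G/G_r^{(k)}$ to $Q=E/E_r^{(k)}$ and an isomorphism on $H_1(-;\Z Q)$. Then it induces an isomorphism $G/G_r^{(k+1)}\to E/E_r^{(k+1)}$.
\end{lemma}

\begin{proof}
The group $G_r^{(k)}/G_r^{(k+1)}$ is $H_1(G;\Z Q)$ modulo $\Z$-torsion, and likewise for $E$. Apply the five lemma.
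\end{proof}

\begin{remark}\label{finger}
Let $O$ be a link in a 3-manifold $Y$, and consider a curve or a band in $Y-O$. Pushing a finger of it across $O$ multiplies its homotopy class in $Y-O$ by a chosen conjugate of a meridian or its inverse. The move is an isotopy in $Y$. So finger moves can multiply the homotopy class by any element of the normal closure of the meridians.
\end{remark}

A perfect subgroup lies in every term of both derived series. An epimorphism with perfect kernel therefore preserves all derived quotients and all of the invariants above. The following lemma is of a known type; compare \cite{Ka}.

\begin{lemma}\label{hyp}
For every closed oriented 3-manifold $X$ there are a closed hyperbolic 3-manifold $X'$ and an epimorphism $\pi_1(X')\to\pi_1(X)$ with perfect kernel. They can be found algorithmically from a triangulation of $X$.
\end{lemma}

\begin{proof}
R. Myers \cite{My} proved that every link in $X$ is concordant to one with hyperbolic exterior. So there is a knot $J\subset X\times\{0\}$ with hyperbolic exterior that bounds a smooth disc $\Delta$ in $X\times[0,1)$. Let $\mu$ be its meridian and let $\lambda$ be the boundary of a parallel disc $\Delta'$. By Thurston's Dehn surgery theorem, the filling $X'$ along $\mu+k\lambda$ is hyperbolic for large $k$. Both $\mu$ and $\lambda$ are null-homotopic in $X$, so $\pi_1(X')$ maps onto $\pi_1(X)$.

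In the universal cover $\widetilde X$, a lift of $\lambda$ bounds a 2-chain $Z$. Together with a lift of $\Delta'$, this chain forms a cycle that can be pushed into $\widetilde X\times\{1\}$. The cycle therefore has intersection number zero with every lift of $\Delta$. Hence $Z$ has intersection number zero with every lift of $J$, and the lifts of $\lambda$ are null-homologous in the complement of the lifts of $J$. The first homology of this complement is generated by meridians, and the fillings kill them. So the kernel is perfect.

To find $X'$, enumerate the closed hyperbolic 3-manifolds, which can be recognized \cite{Ma,AFW}, together with the epimorphisms of their groups onto $\pi_1(X)$. From an epimorphism of finitely presented groups one can compute finitely many normal generators of the kernel. The kernel is perfect exactly when each of these is a product of commutators of kernel elements. Such expressions can be searched for, and the first part of the proof shows that the search succeeds.
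\end{proof}

\section{Realization Theorem}\label{sec:real}

\begin{theorem}\label{realization}
Let $n\geq0$, let $F$ be a finitely generated free group, and let $V$ be a finitely presented right $\Z[F/F^{(n+1)}]$-module. There are a free group $\Phi$ with $F$ as a free factor, and a 3-manifold $X$ with fundamental group $G$, such that
\begin{enumerate}
\item $\Gamma_n(X)=G/G^{(n+1)}\cong\Phi/\Phi^{(n+1)}$, and
\item $V$ embeds $F$-equivariantly in $\A_n(X)$.
\end{enumerate}
We may take $X$ to be a link exterior, or to be closed and hyperbolic.
\end{theorem}

We first construct $X$, and then compute its homology in three lemmas.

Present $V$ with generators $v_1,\dots,v_p$ and relations $\sum_i v_iB_{ij}=0$ for $1\leq j\leq m$, where $m\geq1$. Lift the coefficients to $\Z F$, and write
\[
B_{ij}=\sum_{g\in S}b_{ij}(g)\,g
\]
for a finite nonempty set $S\subset F$. Let $F(a,b)$ be free of rank two, and fix a word $d\in F(a,b)^{(n)}$ that is not in $F(a,b)^{(n+1)}$. Put
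\[
\Phi=F*F(a_0,b_0)*\dots*F(a_m,b_m),\qquad \Gamma=\Phi/\Phi^{(n+1)},\qquad d_j=d(a_j,b_j).
\]
Fix a basis of $\Phi$ consisting of a basis of $F$ and the $a_j$ and $b_j$. For $1\leq j\leq m$ define
\[
\kappa_j=[d_0,d_j]\in\Phi^{(n+1)},\qquad y_j=(d_0^2-d_0)(d_j^2-d_j)\in\Z\Phi^{(n)}.
\]
Then define, with the factors in any fixed order,
\[
P=\prod_{j=1}^m\prod_{g\in S}g\,y_j\,g^{-1}=\sum_hP(h)\,h .
\]
This element lies in $\Z\Phi^{(n)}$ and has augmentation zero. Finally, let $\pi$ be generated by $\Phi$ and new letters $z_1,\dots,z_p$, with relators
\[
R_i=z_i\cdot\prod_h\bigl(hz_ih^{-1}\bigr)^{-P(h)}\cdot\prod_{j=1}^m\prod_{g\in S}\bigl(g\kappa_jg^{-1}\bigr)^{b_{ij}(g)},\qquad 1\leq i\leq p .
\]
Sending each $z_i$ to $1$ defines an epimorphism $\theta\colon\pi\to\Gamma$. Every factor of $R_i$ is trivial in $\Gamma$. So by \eqref{conj} and \eqref{comm}, in $\Z\Gamma$ we have
\begin{gather}
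\fox{R_i}{z_l}=\begin{cases}1-P&\text{if }l=i,\\0&\text{otherwise,}\end{cases}\label{dz}\\
\fox{R_i}{\xi}=\sum_{j=1}^mB_{ij}\Bigl((1-d_j)\fox{d_0}{\xi}+(d_0-1)\fox{d_j}{\xi}\Bigr)\label{dxi}
\end{gather}
for each basis element $\xi$ of $\Phi$.

Let $Y$ be the connected sum of $p$ copies of $S^1\times S^2$, with core circles $z_1,\dots,z_p$. Let $O$ be a trivial link in a ball of $Y$ with one component for each basis element of $\Phi$. Then $\pi_1(Y-O)$ is free on the $\xi$ and the $z_i$. Killing $\Phi$ sends $R_i$ to $z_i$, because $P$ has augmentation zero. By Remark \ref{finger} there is a link $\mathcal R\subset Y-O$ that represents the words $R_i$ and is isotopic in $Y$ to the union of the core circles.

Zero surgery on $O$ turns $Y$ into the boundary of a 4-dimensional 1-handlebody. Attach 2-handles to it along $\mathcal R$, with any framings, and call the result $W$. Then $W$ is homotopy equivalent to the presentation complex $K$ of $\pi$. Integral surgery on $\mathcal R$ turns $Y$ into $S^3$, and $O$ into a link $L$. So $\partial W$ is the union of the exterior of $L$ and a collection of solid tori whose cores represent the basis elements $\xi$.

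We treat two cases at once:
\begin{itemize}
\item $X=\partial W$ and $T=\emptyset$;
\item $X$ is the exterior of $L$ and $T$ is the union of these solid tori.
\end{itemize}
In both cases $G=\pi_1(X)$ maps onto $\pi$.

\begin{lemma}\label{sequence}
Let $Q=\Phi/\Phi^{(k)}$ with $0\leq k\leq n+1$, regarded as a quotient of $\pi$ through $\theta$. There is an exact sequence of right $\Z Q$-modules
\[
0\to H^2(W,T;\Z Q)\to H_1(X;\Z Q)\to H_1(W;\Z Q)\to0 .
\]
The module on the left has generators $e_1,\dots,e_p$, and its relations are $e_i(1-P)=0$ together with
\begin{equation}\label{rel}
\sum_ie_i\fox{R_i}{\xi}\,\epsilon_\xi=0
\end{equation}
for each basis element $\xi$. Here $\epsilon_\xi=1$ if $T=\emptyset$, and $\epsilon_\xi=\xi-1$ otherwise.
\end{lemma}

\begin{proof}
The element $1-P$ has augmentation one, so it is nonzero in the domain $\Z Q$. By \eqref{dz}, $H_2(W;\Z Q)=0$. Duality identifies $H_2(W,X)$ with $H^2(W,T)$, and $H_1(W,X)$ with $H^3(W,T)=0$. The sequence is therefore part of the exact sequence of $(W,X)$.

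The coboundary of a cellular 1-cochain $\varphi$ on $K$ is
\[
\sum_ie_i\Bigl(\sum_\xi\fox{R_i}{\xi}\varphi(\xi)+\sum_l\fox{R_i}{z_l}\varphi(z_l)\Bigr).
\]
This gives the presentation when $T=\emptyset$. Otherwise $(W,T)$ is homotopy equivalent to the mapping cylinder pair of the map from the disjoint union of the circles $\xi$ to $K$. Restriction of 1-cochains to these circles is onto. Hence $H^2(W,T)$ is the quotient of $C^2(K)$ by the coboundaries of those $\varphi$ that restrict to a coboundary on each circle. This condition says that $\varphi(\xi)\in(\xi-1)\Z Q$ for each $\xi$.
\end{proof}

\begin{lemma}\label{lower}
The composite $G\to\pi\to\Gamma$ has kernel $G^{(n+1)}=G_r^{(n+1)}$.
\end{lemma}

\begin{proof}
We show by induction on $k\leq n+1$ that the maps $\Phi\to\pi\leftarrow G$ induce isomorphisms modulo the $k$th terms of the rational derived series. This is trivial for $k=0$.

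Suppose it holds for some $k\leq n$. The common quotient is $Q=\Phi/\Phi^{(k)}$, and the map $\pi\to Q$ is induced by $\theta$. In $\Z Q$ we have $P=0$. So by \eqref{dz} the cellular chain complex of $K$ relative to the wedge of the circles $\xi$ is acyclic. Also $H^2(W,T;\Z Q)=0$ by Lemma \ref{sequence}. Thus both maps are isomorphisms on $H_1(-;\Z Q)$, and Lemma \ref{step} completes the induction.

The groups $H_1(X;\Z Q)\cong\Phi^{(k)}/\Phi^{(k+1)}$ for $k\leq n$ are torsion-free. So the two derived series of $G$ agree through the term $n+1$.
\end{proof}

Now put $H=H^2(W,T;\Z\Gamma)$, and let $\rho_j=\sum_ie_iB_{ij}\in H$. The next lemma is the key step.

\begin{lemma}\label{key}
The module $H$ is presented by the generators $e_i$ and the relations $e_i(1-P)=0$ and $\rho_j=0$.
\end{lemma}

\begin{proof}
By \eqref{dxi}, each relation \eqref{rel} is a combination of the relations $\rho_j=0$. It remains to prove that $\rho_j=0$ in $H$.

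For $j\geq1$ and $\xi\in\{a_j,b_j\}$, relation \eqref{rel} gives, in both cases,
\[
\rho_j(d_0-1)\fox{d_j}{\xi}(\xi-1)=0 .
\]
Add these two equations and use the identity $\sum_\xi\fox{d_j}{\xi}(\xi-1)=d_j-1$. The result is $\rho_j(d_0-1)(d_j-1)=0$.

The subgroup $A=\Phi^{(n)}/\Phi^{(n+1)}$ of $\Gamma$ is abelian and normal. The elements $d_0$, $d_j$, $y_j$ and $P$, and all of their conjugates, lie in the commutative ring $\Z A$. In this ring $y_j=(d_0-1)(d_j-1)d_0d_j$, so
\begin{equation}\label{killed}
\rho_jy_j=0 .
\end{equation}
For $g\in S$ we have $e_ig\,(1-g^{-1}Pg)=e_i(1-P)g=0$. By commutativity, the element
\[
N=\prod_{g\in S}(1-g^{-1}Pg)\in\Z A
\]
annihilates every $e_ig$ with $g\in S$. Hence $\rho_jN=0$.

On the other hand, $gy_jg^{-1}$ is one of the factors of $P$, so $y_j$ divides $g^{-1}Pg$ in $\Z A$ for every $g\in S$. Thus $N\equiv1$ modulo $y_j\Z A$, and \eqref{killed} gives $\rho_j=\rho_jN=0$.
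\end{proof}

\begin{proof}[Proof of Theorem \ref{realization}]
Part (1) is Lemma \ref{lower}. By Lemma \ref{sequence}, $H$ is a submodule of $H_1(X;\Z\Gamma)$. Its generators are annihilated by $1-P\neq0$, so $H\subset\A_n(X)$. By Lemma \ref{key}, $v_i\mapsto e_i$ defines an $F$-equivariant map $V\to H$. We show that this map is injective.

Let $\Lambda=F/F^{(n+1)}$ and $\Lambda'=F(a,b)/F(a,b)^{(n+1)}$. Map $\Gamma$ to $\Lambda\times\Lambda'$ by sending $F$ to the first factor and each pair $(a_j,b_j)$ to $(a,b)$. Put
\[
U=\Z\Lambda'/(d^2-d-1)\Z\Lambda',
\]
and let $u\in U$ be the class of $1$. The element $d$ has infinite order in $\Lambda'$. So as an abelian group, $U$ is a direct sum of copies of $\Z[d^{\pm1}]/(d^2-d-1)\cong\Z^2$, and $u$ is part of a basis.

Regard $V\otimes_\Z U$ as a $\Z\Gamma$-module through $\Lambda\times\Lambda'$. Each factor $gy_jg^{-1}$ of $P$ acts as $(d^2-d)^2$ on the second tensor factor. It therefore fixes $v\otimes u$ for every $v\in V$. Also $\sum_i(v_i\otimes u)B_{ij}=0$. By Lemma \ref{key}, $e_i\mapsto v_i\otimes u$ defines a homomorphism $H\to V\otimes U$. The composite $V\to H\to V\otimes U$ is $v\mapsto v\otimes u$, which is injective.

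This proves the theorem for a link exterior and for a closed manifold. Lemma \ref{hyp} makes the closed manifold hyperbolic.
\end{proof}

\section{The Word Problem in Derived Quotients}\label{sec:word}

Fix a deterministic Turing machine whose halting problem is complete among the recursively enumerable sets. It has a finite set of states, including a halting state $h$, and a finite alphabet $\Sigma$ containing a blank $\square$. For each state $q\neq h$ and each $s\in\Sigma$ there is one instruction $(q,s)\mapsto(q',s',\varepsilon)$, where $\varepsilon=\pm1$ is the direction of motion.

Let $\Sigma^+=\Sigma\cup\{\vdash,\dashv\}$. A \emph{tape} is a sequence $(s_i)$ indexed by a finite interval of integers, which begins with $\vdash$, ends with $\dashv$, and otherwise has entries in $\Sigma$. A \emph{configuration} $c$ is a state $q$ together with a tape whose interval contains $0$, the position of the head. If $q\neq h$, then $c$ has a successor:
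\begin{itemize}
\item If $s_0\in\Sigma$, we write $s'$ in cell $0$, pass to state $q'$, and renumber the cells so that cell $\varepsilon$ becomes cell $0$.
\item If $s_0$ is an end marker, we move the marker outward by one cell and write $\square$ in cell $0$.
\end{itemize}
We call $c$ \emph{halting} if this process reaches the state $h$. A configuration is halting if and only if its successor is.

Let $\mathcal L=\Z^{\Sigma^+}\wr\Z$. This group is generated by $t$ and by commuting elements $a_{s,i}$, for $s\in\Sigma^+$ and $i\in\Z$, with $t^{-1}a_{s,i}t=a_{s,i+1}$. Put $x_{s,i}=a_{s,i}-1$. Let $V_0$ be the right $\Z\mathcal L$-module with one generator $v_q$ for each state, subject to $v_h=0$ and, for $q\neq h$, the relations
\begin{equation}\label{tm}
\begin{aligned}
v_q\,x_{s,0}&=v_{q'}\,t^{\varepsilon}x_{s',0}\qquad\text{for each instruction }(q,s)\mapsto(q',s',\varepsilon),\\
v_q\,x_{\dashv,0}&=v_q\,x_{\square,0}\,x_{\dashv,1},\\
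v_q\,x_{\vdash,0}&=v_q\,x_{\square,0}\,x_{\vdash,-1}.
\end{aligned}
\end{equation}
To a configuration $c$ we assign the element $[c]=v_q\prod_ix_{s_i,i}$.

\begin{lemma}\label{machine}
If $c$ is halting then $[c]=0$ in $V_0$. Otherwise $[c]$ has infinite additive order.
\end{lemma}

\begin{proof}
Let $c'$ be the successor of $c$. Multiply the appropriate relation \eqref{tm} by $\prod_{i\neq0}x_{s_i,i}$, and use $t^\varepsilon x_{s,i}=x_{s,i-\varepsilon}t^\varepsilon$. This gives $[c]=[c']t^k$ for some $k\in\{0,\pm1\}$, which proves the first claim.

For the second claim, let $\overline R$ be the quotient of $\Z\mathcal L$ by the two-sided ideal generated by the $x_{s,i}^2$. In $\overline R$ we have $a_{s,i}^{-1}=1-x_{s,i}$. The free $\overline R$-module on the $v_q$ has a $\Z$-basis consisting of the monomials $v_q\,w\,t^k$, where $w$ is a squarefree monomial in the $x_{s,i}$. Define an additive map $f$ from this free module to $\Z$ as follows. It takes the value $1$ on the monomials $[c]t^k$ with $c$ not halting, and the value $0$ on all other monomials. Then $f$ is invariant under right multiplication by $t$, and it vanishes on $v_h\overline R$.

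Multiply one of the relations \eqref{tm} on the right by a monomial $w$ in the $x_{s,i}$. We claim that the left side has the form $[c]$ if and only if the right side has the form $[c']t^k$, and that $c'$ is then the successor of $c$. For the first relation, $x_{s,0}w$ is the monomial of a tape exactly when $x_{s',0}w$ is. In that case cells $\pm1$ belong to the tape, because cell $0$ carries no end marker. For the second relation, $x_{\dashv,0}w$ is the monomial of a tape exactly when $x_{\square,0}x_{\dashv,1}w$ is. The third relation is symmetric to the second.

So $f$ takes equal values on the two sides, and it induces a homomorphism $V_0\to\Z$. This homomorphism sends $[c]$ to $1$ whenever $c$ is not halting.
\end{proof}

\begin{theorem}\label{word}
For each $n\geq2$ there are a link exterior and a closed hyperbolic 3-manifold for which both $G/G^{(n+1)}$ and $G/G_r^{(n+1)}$ have unsolvable word problem. More precisely, there are words $\eta_c\in G^{(n)}=G_r^{(n)}$, computable from $c$, such that $\eta_c\in G^{(n+1)}$ if $c$ is halting and $\eta_c\notin G_r^{(n+1)}$ otherwise.
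\end{theorem}

\begin{proof}
Let $F$ be free on $t$ and $b$, and let $\Lambda=F/F^{(n)}$. Choose a nontrivial element $\alpha$ of $F^{(n-1)}/F^{(n)}$. By the Magnus embedding, this group is a submodule of a free module over the domain $\Z[F/F^{(n-1)}]$.

Identify $\Sigma^+$ with a set of integers. Since $n\geq2$, the elements $b^st^i$ are distinct in $F/F^{(n-1)}$. So the conjugates $a_{s,i}=(b^st^i)^{-1}\alpha\,b^st^i$ are linearly independent over $\Z$. Together with $t$ they generate a copy of $\mathcal L$ in $\Lambda$. The module $V=V_0\otimes_{\Z\mathcal L}\Z\Lambda$ is finitely presented, and it contains $V_0$ because $\Z\Lambda$ is free over $\Z\mathcal L$.

Apply Theorem \ref{realization} to $V$, with $n-1$ in place of $n$. We obtain $X$ with $G^{(n)}=G_r^{(n)}$ and an $\mathcal L$-equivariant embedding $V_0\subset G^{(n)}/G^{(n+1)}$. Fix words in $G$ that represent the $v_q$, and words that lift the finitely many generators $t$ and $a_{s,0}$ of $\mathcal L$. Expanding $[c]$ then produces a word $\eta_c\in G^{(n)}$ that represents it.

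The torsion subgroup of $G^{(n)}/G^{(n+1)}$ is $G_r^{(n+1)}/G^{(n+1)}$. The theorem now follows from Lemma \ref{machine}.
\end{proof}

\begin{corollary}
There are a link group and a closed hyperbolic 3-manifold group $G$ for which $G/G^{(3)}$ is not residually finite.
\end{corollary}

\begin{proof}
One can enumerate the trivial words of $G/G^{(3)}$. One can also enumerate its finite quotients, which are the finite quotients of $G$ of derived length at most three. Residual finiteness would therefore solve the word problem.
\end{proof}

\section{Altering the Ranks and Degrees}\label{sec:surgery}

In this section $n\geq1$, and $X$ is either a link exterior or a closed oriented 3-manifold with $\beta_1(X)>0$. We construct manifolds $X'$ of the same kind as $X$. Both constructions are algorithmic in the given words and do not require deciding whether any word is trivial.

\begin{lemma}\label{rank}
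Given $\alpha,\beta\in G_r^{(n)}$, one can construct $X'$ with $\Gamma_n(X')\cong\Gamma_n(X)$ and the following properties.
\begin{enumerate}
\item If $[\alpha,\beta]$ is nonzero in $H_1(X;\mathcal K_n)$, then $r_n(X')=r_n(X)-1$.
\item If $\alpha,\beta\in G_r^{(n+1)}$, then $\Gamma_{n+1}(X')\cong\Gamma_{n+1}(X)$, and the modules $H_1(X';\Z\Gamma_n)$ and $H_1(X;\Z\Gamma_n)$ are equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed a once-punctured torus in $X$ so that the cores of its two bands represent $\alpha$ and $\beta$. Its boundary $J$ represents $[\alpha,\beta]$. If $X$ is a link exterior, obtain this surface by Remark \ref{finger} from one with unknotted boundary in a ball, so that $J$ is unknotted in $S^3$.

Let $Y$ be the exterior of $J$ in $X$. Let $\mu$ be the meridian of $J$, and $\lambda$ the longitude that lies on the surface. Let $X'$ be the filling of $Y$ along $\mu+\lambda$. It is a manifold of the same kind as $X$.

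The groups $G$ and $\pi_1(X')$ both map onto $E=\pi_1(Y)/\langle\!\langle\mu,\lambda\rangle\!\rangle$. For any quotient $Q$ of $E$, the first homology groups of $G$, $E$ and $\pi_1(X')$ with coefficients in $\Z Q$ are the quotients of $H_1(Y;\Z Q)$ by the submodules generated by
\[
\mu,\qquad \mu\text{ and }\lambda,\qquad \mu+\lambda,
\]
respectively. If $\alpha$ and $\beta$ are trivial in $Q$, then the surface lifts to the $Q$-cover. So $\lambda=0$ in $H_1(Y;\Z Q)$, and the three quotients coincide. Applying Lemma \ref{step} for $k=0,\dots,n$ gives $\Gamma_n(X')\cong\Gamma_n(X)$. Under the hypothesis of (2), the same argument applies for $k=n+1$, which proves (2).

For (1), use coefficients in $\mathcal K_n$. Each boundary torus of $X$ has nontrivial image in $\Gamma_n$ and is therefore acyclic. So $H_1(\partial Y)$ has basis $\mu,\lambda$. By duality, the kernel of $H_1(\partial Y)\to H_1(Y)$ is one-dimensional. In $H_1(X)$ the class $\mu$ vanishes and $\lambda$ does not, so this kernel is spanned by $\mu$. Hence $H_1(Y)=H_1(X)$, and $H_1(X')$ is its quotient by the nonzero class $\lambda$.
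\end{proof}

\begin{lemma}\label{degree}
Suppose that $r_n(X)=0$ and that $\psi\colon G\to\Z$ is onto. Given $\eta\in G_r^{(n)}$, one can construct $X'$ with $\Gamma_n(X')\cong\Gamma_n(X)$ and $r_n(X')=0$, such that
\[
\delta_n^{X'}(\psi)=\delta_n^X(\psi)\ \text{ if }\eta\in G_r^{(n+1)},\qquad
\delta_n^{X'}(\psi)>\delta_n^X(\psi)\ \text{ otherwise.}
\]
\end{lemma}

\begin{proof}
Choose $x\in G$ with $\psi(x)=1$. Attach to $X\times[0,1]$ a 1-handle $w$, and then a 2-handle along
\[
R=w\cdot(\eta x)\,w\,(\eta x)^{-1}\cdot x\,w^{-1}x^{-1}.
\]
Call the resulting cobordism $W$, and its upper end $X'$. Killing $G$ sends $R$ to $w$. So if $X$ is a link exterior, Remark \ref{finger} lets us choose the attaching circle so that the two handles cancel once the link is filled in. Then $X'$ is again a link exterior.

Killing $w$ retracts $\pi_1(W)$ onto $G$, and we use this retraction to pull back coefficients. The relative chain complex of $(W,X)$ has one generator in each of the degrees $2$ and $1$. Its differential is given, up to the involution of the group ring, by
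\[
\fox Rw=1+(\eta-1)x .
\]
The complex of $(W,X')$ is the dual one, in degrees $3$ and $2$.

If $\eta$ is trivial in the coefficient group, then both complexes are acyclic. This holds for $G/G_r^{(k)}$ with $k\leq n$. So Lemma \ref{step} shows that $X$, $W$ and $X'$ have the same group $\Gamma_n$. If $\eta\in G_r^{(n+1)}$, then both complexes are also acyclic over $\Z\Gamma_n$, and the degrees agree.

Otherwise $\eta-1$ is a nonzero element of $\K_n$, so $1+(\eta-1)x$ has degree one in $\K_n[t^{\pm1}]$. Take coefficients in this ring. Then $H_1(W,X)$ and $H_2(W,X')$ have dimension one over $\K_n$, and all other relative homology groups vanish. The map $H_0(X)\to H_0(W)$ is an isomorphism. So we have exact sequences
\begin{gather*}
0\to H_1(X)\to H_1(W)\to H_1(W,X)\to0,\\
H_2(W,X')\to H_1(X')\to H_1(W)\to0 .
\end{gather*}
Thus $H_1(X')$ has dimension $\delta_n^X(\psi)+1$ or $\delta_n^X(\psi)+2$ over $\K_n$. In particular it is a torsion module.
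\end{proof}

\section{Applications}\label{sec:app}

\subsection{Computing the ranks and degrees}

A 3-manifold is given by a triangulation, and a primitive class $\psi$ by a cocycle. For links one may equally use diagrams, since a diagram with a given link exterior can be found by enumeration.

\begin{proposition}\label{upper}
The invariants $r_n$, $\delta_n$ and $\overline\delta_n$ are computable for $n\leq1$. For every $n$ they are computable with an oracle for the halting problem.
\end{proposition}

\begin{proof}
Suppose that equality in $\Gamma_n$ can be decided. Then common multiples in the Ore domain $\Z[\ker\psi]$ can be found by search, so the operations and equality in $\K_n$ are computable. The Euclidean algorithm in $\K_n[t^{\pm1}]$ diagonalizes the Fox matrix of a presentation of $G$. The rank and the degrees can be read off from the diagonal form \cite[Section 6]{Ha}.

Equality in the free abelian group $\Gamma_0$ is decidable. A word in $G_r^{(1)}$ lies in $G_r^{(2)}$ exactly when its vector of Fox derivatives lies in the $\Q\Gamma_0$-span of the vectors of the relators. This is a submodule membership problem over a commutative Laurent polynomial ring, which Gr\"obner bases decide. So equality in $\Gamma_1$ is decidable, uniformly in the presentation.

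For general $n$, a word of $G_r^{(k)}$ lies in $G_r^{(k+1)}$ exactly when some nonzero power of it is a product of commutators of elements of $G_r^{(k)}$. By induction, the words in $G_r^{(n+1)}$ can be enumerated, uniformly in the presentation. The oracle therefore decides equality in $\Gamma_n$.
\end{proof}

\begin{theorem}\label{main}
For $n\leq1$ the invariants $r_n$, $\delta_n$ and $\overline\delta_n$ of compact orientable 3-manifolds are computable. For each $n\geq2$, each of them is Turing equivalent to the halting problem, already for link exteriors and already for closed hyperbolic 3-manifolds. In each of these two classes it is undecidable whether $r_n=0$, and $\delta_n=\overline\delta_n$ remains uncomputable among the manifolds with $r_n=0$.
\end{theorem}

\begin{proof}
By Proposition \ref{upper}, it remains to reduce the halting problem to each invariant for $n\geq2$. By Lemma \ref{hyp}, in the closed case we may ignore hyperbolicity. Let $X$ and the words $\eta_c$ be as in Theorem \ref{word}.

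We first remove the rank. The space $H_1(X;\mathcal K_n)$ is spanned by the classes of elements of $G_r^{(n+1)}$. Each such element has a nonzero power that is a product of commutators of elements of $G_r^{(n)}$. So if $r_n(X)>0$, some such commutator has nonzero class, and Lemma \ref{rank} lowers the rank without changing $\Gamma_n$.

After finitely many steps we reach a fixed manifold $X_0$, with group $G_0$, such that $r_n(X_0)=0$ and $\Gamma_n(X_0)\cong\Gamma_n(X)$. Fix words that describe this isomorphism on generators, and use them to rewrite the $\eta_c$ in $G_0$. Then $\eta_c\in(G_0)_r^{(n)}$, and $\eta_c$ is trivial in $\Gamma_n(X_0)$ if and only if $c$ is halting.

For the degrees, fix an epimorphism $\psi\colon G_0\to\Z$ and apply Lemma \ref{degree} to $X_0$ and $\eta_c$. This gives a computable family of manifolds with $r_n=0$. Their degree $\delta_n(\psi)=\overline\delta_n(\psi)$ equals the constant $\delta_n^{X_0}(\psi)$ if and only if $c$ is halting.

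For the rank, let $X_1=X_0\#(S^1\times S^2)$ in the closed case. In the link case, let $X_1$ be the exterior of the link with a split unknot added. Then $\pi_1(X_1)=G_0*\langle g\rangle$. This group retracts onto $G_0$, so $\Gamma_n(X_0)$ embeds in $\Gamma_n(X_1)$. It follows that $H_0(X_0)$ and $H_1(X_0)$ vanish with coefficients in the skew field of $\Gamma_n(X_1)$. Computing with $X_0\vee S^1$ gives $r_n(X_1)=1$.

Apply Lemma \ref{rank} to $X_1$ with $\alpha=\eta_c$ and $\beta=g\eta_cg^{-1}$, and call the result $X_c$. If $c$ is halting, then $r_n(X_c)=1$ by part (2) of the lemma. If $c$ is not halting, then $\alpha$ and $\beta$ are nontrivial commuting elements of $\Gamma_n(X_1)$. By \eqref{comm},
\[
\fox{[\alpha,\beta]}{g}=(\alpha-1)(1-\beta)\neq0
\]
in the domain $\Z\Gamma_n(X_1)$. The derivation $\partial/\partial g$ vanishes on $G_0$ and defines a linear functional on $H_1(X_1;\mathcal K_n)$. So $[\alpha,\beta]$ has nonzero class there, and $r_n(X_c)=0$ by part (1). Thus $r_n(X_c)=0$ if and only if $c$ is not halting.
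\end{proof}

\subsection{Comparing solvable quotients}

\begin{corollary}\label{iso}
For each $n\geq2$ there is no algorithm that decides whether two link exteriors, or two closed hyperbolic 3-manifolds, have isomorphic groups $\Gamma_{n+1}$. Nor is there one that decides whether their modules $H_1(X;\Z\Gamma_n)$ are equivalent.
\end{corollary}

\begin{proof}
Compare the manifolds $X_c$ and $X_1$ from the proof of Theorem \ref{main}, after applying Lemma \ref{hyp} in the closed case. If $c$ is halting, then the groups are isomorphic and the modules are equivalent, by Lemma \ref{rank}(2). Otherwise the ranks $r_n$ differ, so the modules are not equivalent. The groups are then not isomorphic either, because $r_n$ is the rank over $\Z\Gamma_n$ of the term $(\Gamma_{n+1})_r^{(n+1)}$ of the rational derived series of $\Gamma_{n+1}$.
\end{proof}

\begin{thebibliography}{AFW}

\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{Decision problems for 3-manifolds and their fundamental groups}, Geom. Topol. Monogr. 19 (2015), 201--236.

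\bibitem[Co]{Co} T. Cochran, \emph{Noncommutative knot theory}, Algebr. Geom. Topol. 4 (2004), 347--398.

\bibitem[COT]{COT} T. Cochran, K. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003), 433--519.

\bibitem[FL]{FL} S. Friedl and W. L\"uck, \emph{$L^2$-Euler characteristics and the Thurston norm}, Proc. Lond. Math. Soc. 118 (2019).

\bibitem[Ha]{Ha} S. Harvey, \emph{Higher-order polynomial invariants of 3-manifolds giving lower bounds for the Thurston norm}, Topology 44 (2005), 895--945.

\bibitem[Ho]{Ho} P. Horn, \emph{On computing the first higher-order Alexander modules of knots}, Exp. Math. 23 (2014).

\bibitem[Ka]{Ka} A. Kawauchi, \emph{Almost identical imitations of $(3,1)$-dimensional manifold pairs}, Osaka J. Math. 26 (1989).

\bibitem[Kh]{Kh} O. Kharlampovich, \emph{A finitely presented solvable group with unsolvable word problem}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981).

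\bibitem[LS]{LS} M. Lohrey and B. Steinberg, \emph{Tilings and submonoids of metabelian groups}, Theory Comput. Syst. 48 (2011).

\bibitem[Ma]{Ma} J. Manning, \emph{Algorithmic detection and description of hyperbolic structures on closed 3-manifolds with solvable word problem}, Geom. Topol. 6 (2002).

\bibitem[My]{My} R. Myers, \emph{Homology cobordisms, link concordances, and hyperbolic 3-manifolds}, Trans. Amer. Math. Soc. 278 (1983), 271--288.

\bibitem[Re]{Re} V. Remeslennikov, \emph{An example of a group, finitely presented in the variety $\mathfrak A^5$, with unsolvable word problem}, Algebra i Logika 12 (1973).

\bibitem[St]{St} R. Strebel, \emph{Homological methods applied to the derived series of groups}, Comment. Math. Helv. 49 (1974), 302--332.

\bibitem[TW]{TW} J. Tollefson and N. Wang, \emph{Taut normal surfaces}, Topology 35 (1996).

\bibitem[Um]{Um} U. Umirbaev, \emph{Occurrence problem for free solvable groups}, Algebra and Logic 34 (1995).

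\end{thebibliography}

\end{document}
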